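\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Relaxation of Brownian Hard Spheres at Finite Pressure in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Brownian hard spheres in three dimensions, held at any finite pressure and started with finite entropy per particle, approach the set of Gibbs measures on a time scale independent of the number of spheres. The diameters need not be equal, and no smallness or mixing condition is imposed. The main step is a connectivity theorem for infinite packings, obtained by opening the smallest gaps with optimal transport maps, one scale after another.
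\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behaviour of a large number $N$ of Brownian hard spheres. At fixed volume their joint density solves
\begin{equation}\label{eq:heat}
\begin{cases}\partial_t f=\Delta f&\text{in }\Omega=\{(x_1,\dots,x_N): |x_i-x_j|>\frac12(\sigma_i+\sigma_j)\text{ for }i\ne j\},\\
\partial_\nu f=0&\text{on }\partial\Omega,\end{cases}
\end{equation}
where $\sigma_1,\dots,\sigma_N$ are the diameters. At fixed pressure the size of the container diffuses as well. We ask whether, as $N\to\infty$, such a system can stay out of equilibrium forever while its pressure remains finite.

This is the problem of dynamical arrest for the basic model of a colloidal glass. Mean-field theory predicts arrest at finite pressure \cite{MKZ,PZ}. In finite dimension the arrested states are expected to have a finite lifetime, but to our knowledge this has not been proved for hard spheres.

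For smooth interactions the free energy method \cite{Holley,GPV} answers questions of this kind. Fritz, R{\oe}lly and Zessin \cite{FRZ} use it to show that translation-invariant stationary states of finite specific entropy are canonical Gibbs measures. Eckmann and Procaccia \cite{EP} argue against ergodicity breaking in glass formers with soft potentials, and explicitly exclude hard cores. The obstacle for hard cores is geometric. A density which dissipates no entropy is only constant on each connected component of the configuration space, and there can be many components; see \cite{Kahle,BBK,HNLMK} for examples and related questions. For lattice gases with kinetic constraints, ergodicity in the thermodynamic limit holds at all densities for some models \cite{TBF} and fails for others \cite{TB}.

The results on dense Brownian hard spheres that we know of concern equilibrium. Tanemura \cite{Tan} constructs the infinite dynamics, and Osada \cite{Osada} proves that a tagged sphere diffuses under Gibbs measures of any activity. Fradon and R{\oe}lly \cite{FR} characterise the canonical Gibbs measures by a detailed balance equation for the infinite dynamics. We do not use these results. Under a Gibbs measure of finite activity, very small gaps between spheres form only finite clusters. Out of equilibrium they may form infinite load-bearing networks, on infinitely many scales, and it is these networks that have to be undone.

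Our main result, Theorem \ref{thm:main}, rules out arrest in dimensions two and three. At any pressure, the total time during which the local statistics are far from all Gibbs measures is bounded independently of $N$. Two estimates are combined. First, finite pressure forces the spheres with \emph{two} gaps below $\delta$ to have density $o(\delta)$. Second, every finite rearrangement of a packing in $\R^d$ can be carried out by a continuous motion of finitely many spheres, provided this density is $o(\delta^{(d-1)/2})$. The second statement, Theorem \ref{thm:geom}, is the main new ingredient. The two exponents agree exactly when $d=3$.

Several tools are classical. The first estimate is a quantitative form of the principle that reflected Brownian motion does not charge corners \cite{RW}. The second uses Laguerre cells of prescribed volume \cite{AHA}, cut off by balls as in \cite{LMSS}, and displacement interpolation \cite{McCann}. It also uses the fact, familiar from the theory of jamming \cite{Wyart}, that a sideways displacement opens a contact at second order.

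Section \ref{sec:setting} defines the dynamics and the Gibbs measures. Section \ref{sec:main} states the results and isolates two conditions which imply the Gibbs property. These are checked in Sections \ref{sec:pressure} and \ref{sec:gaps}. Section \ref{sec:geom} contains the geometric argument, and Section \ref{sec:gibbs} deduces the Gibbs property. Section \ref{sec:ext} treats fixed volume and the hydrodynamic scale.

\section{The equilibrium states and the dynamics}\label{sec:setting}

Fix $d\geq2$ and a maximal diameter $b\geq1$. We write $B_r$ for the open ball of radius $r$ about the origin and $\mu[F]$ for $\int F\dd\mu$. Constants $c,C>0$ never depend on $N$ or on the choice of the diameters in $[1,b]$.

\subsection{Packings and Gibbs measures}
A sphere is a pair $(x,\sigma_x)\in\R^d\times[1,b]$, usually denoted by its centre $x$. The \emph{gap} between two spheres is
\[
g(x,y)=\frac{|x-y|}{\sigma_{xy}}-1,\qquad \sigma_{xy}=\frac{\sigma_x+\sigma_y}2 .
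\]
A \emph{packing} is a set $\omega$ of spheres with non-negative gaps. It is \emph{strict} if all gaps are positive. A sphere in a packing has at most $\kappa:=(4b+1)^d$ gaps below $1$. The space $\X$ of packings is compact and metrisable in the vague topology. We fix a metric $\dist$ for weak convergence of probability measures on $\X$.

\begin{defn}[Pinched spheres]
For $x\in\omega$, let $g_1(x)\leq g_2(x)$ be the two smallest gaps between $x$ and the other spheres, missing gaps being infinite. We set
\[
P_\delta(\omega)=\{x\in\omega: g_2(x)<\delta\},\qquad W(x)=g_1(x)^{-1/2}+g_2(x)^{-1}.
\]
\end{defn}

Given an open ball $B$, list the $n$ spheres centred in $B$ in uniformly random order, and let $X_B\in B^n$ be the list of their centres. The \emph{environment} $e_B$ consists of $n$, the list of their diameters, and the spheres centred outside $B$. Let $\A(e_B)\subset B^n$ be the open set of positions for which every gap involving one of the $n$ spheres is positive.

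\begin{defn}[Gibbs measure]
A probability measure on $\X$ is a \emph{(canonical) Gibbs measure} if almost every packing is strict and, for every open ball $B$, the law of $X_B$ given $e_B$ is almost surely uniform on $\A(e_B)$. The set of translation-invariant Gibbs measures is denoted by $\G$.
\end{defn}

\subsection{Finite systems}
Let $M$ be $\R^d$ or a torus $\T_L=\R^d/L\mathbb Z^d$ with $L\geq10b$. Given $N$ diameters, write $g_{ij}=g(x_i,x_j)$, $g_{\min}=\min_{i\neq j}g_{ij}$ and $\Omega=\{x\in M^N:g_{\min}>0\}$. For non-negative $f\in W^{1,1}(\Omega)$ put
\[
J(f)=\sum_{i=1}^N\int_\Omega|\nabla_{x_i}f|,\qquad
\Pi(f)=\liminf_{\varepsilon\downarrow0}\frac1\varepsilon\int_{\{g_{\min}<\varepsilon\}}f .
\]
Thus $\Pi$ is the rate at which overlaps appear when the spheres are inflated. For a probability density on a torus, $(N+\Pi(f)/d)/L^d$ is the usual virial pressure.

Let $\omega_x$ be the packing defined by $x\in\Omega$, extended periodically if $M$ is a torus. Let $D$ be the whole torus, or a chosen ball if $M=\R^d$. The \emph{local state} of $f$ is the measure on $\X$ given by
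\[
\mu_f[F]=\frac1{|D|}\int_D\int_\Omega F(\omega_x-z)f(x)\dd x\dd z .
\]

\subsection{Dynamics at constant pressure}
Fix $p>0$. The side $L=e^v$ of the torus is now a variable, and we write $V=L^d$ and $x=Ly$ with $y\in\T_1^N$. The state space is $\widehat\Omega=\{(y,v):g_{\min}>0\}$. On this set $V\geq cN$, and we take $N$ so large that $L\geq10b$ throughout $\widehat\Omega$. The isothermal--isobaric ensemble is the probability measure
\[
\dd\pi\propto e^{-pV}\dd x\dd V\propto\exp\big(d(N+1)v-pe^{dv}\big)\dd y\dd v\quad\text{on }\widehat\Omega .
\]

\begin{defn}[Constant pressure dynamics]\label{def:dyn}
Let $\Gamma(F)=e^{-2v}|\nabla_yF|^2+N^{-1}|\partial_vF|^2$. The dynamics is the Markov semigroup of the Dirichlet form $\int\Gamma(F)\dd\pi$, whose domain consists of all $F\in L^2(\pi)\cap H^1_{\rm loc}(\widehat\Omega)$ for which the form is finite. The law at time $t$ is written $h_t\pi$.
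\end{defn}

This is the standard definition of a reflected diffusion on an open set \cite{FOT}. The spheres diffuse as in \eqref{eq:heat}, and the factor $N^{-1}$ makes a pressure imbalance of order one change $\log L$ at a rate of order one.

The entropy and its squared slope, the Fisher information, are
\[
H(h)=\int h\log h\dd\pi,\qquad I(h)=4\int\Gamma(\sqrt h)\dd\pi .
\]
For bounded $F$ in the domain of the form we have
\begin{gather}
H(h_t)\leq H(h_0),\qquad \int_0^\infty I(h_t)\dd t\leq H(h_0),\label{eq:diss}\\
\Big|\int F(h_t-h_s)\dd\pi\Big|^2\leq\|\Gamma(F)\|_\infty H(h_0)\,|t-s|.\label{eq:holder}
\end{gather}
If $h_0$ is bounded above and away from zero, these follow from $\frac{\rm d}{{\rm d}t}H(h_t)=-I(h_t)$ and the Cauchy--Schwarz inequality. The general case follows by truncation, since $H$ and $I$ are lower semi-continuous in $L^1(\pi)$.

Finally, write $h\dd\pi=f_v(x)\dd x\dd v$. The local state of $h$ is the translation-invariant probability measure $\mu^h=\int\mu_{f_v}\dd v$.

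\section{Main result and strategy}\label{sec:main}

\begin{thm}[Main theorem]\label{thm:main}
Let $d\in\{2,3\}$, $b\geq1$ and $p,K>0$. For each large $N$, consider the constant pressure dynamics with any diameters in $[1,b]$ and any initial law with $H(h_0)\leq KN$. Let $\mu_N(t)$ be its local state at time $t$.
\begin{enumerate}[label=(\roman*)]
\item For every $\varepsilon>0$ there are finite $N_0$ and $\tau$, depending only on $\varepsilon,d,b,p,K$, such that
\[
\big|\{t\geq0:\dist(\mu_N(t),\G)>\varepsilon\}\big|\leq\tau\quad\text{for all }N\geq N_0 .
\]
\item The curves $\mu_N$ are relatively compact for locally uniform convergence on $[0,\infty)$. Every limit curve $\mu$, as $N\to\infty$, satisfies
\[
\lim_{t\to\infty}\dist(\mu(t),\G)=0 .
\]
\end{enumerate}
\end{thm}

\begin{rem}
Glassy initial data are allowed. Take any periodic packings of finitely many species with $V\leq CN$, for instance jammed ones, and dilate the centres by a fixed factor, however close to $1$. Randomise each centre in a small fixed ball, the volume in a unit interval, and the labels within each species. The resulting laws have entropy $O(N)$.
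\end{rem}

The proof goes through a criterion for the Gibbs property which only tests spheres away from contact. For an open ball $B$, let $O_B$ be the open set of those $(\sigma,\xi)\in[1,b]\times\X$ for which every sphere of diameter $\sigma$ centred in $\overline B$ has positive gaps with $\xi$. A \emph{test pair} consists of $u\in C_c^\infty(B)$ and a continuous function $G(\sigma,\xi)$ which vanishes outside $O_B$ and depends only on $\sigma$ and on the spheres of $\xi$ in a bounded region.

\begin{thm}\label{thm:gibbs}
Let $d\in\{2,3\}$, and let $\mu$ be a translation-invariant probability measure on $\X$ with the following properties.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} $\mu\big[\sum_{x\in\omega}\nabla u(x)\,G(\sigma_x,\omega\setminus\{x\})\big]=0$ for every test pair.
\item\label{C2} $\mu\big[\sum_{x\in\omega\cap B_1}W(x)\big]<\infty$.
\end{enumerate}
Then $\mu\in\G$.
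\end{thm}

Condition \ref{C1} comes from the vanishing of the slope, and \ref{C2} from the finiteness of the pressure. The first is not sufficient by itself: a randomly translated close-packed crystal with sparse periodic vacancies satisfies it vacuously.

A \emph{motion} is a continuous path of strict packings along which only finitely many spheres move. Theorem \ref{thm:gibbs} rests on the following deterministic result, valid in every dimension.

\begin{thm}\label{thm:geom}
For $d\geq2$ and $b\geq1$ there is $\varepsilon_0>0$ with the following property. Let $\omega$ be a strict packing such that, for some $\bar\delta>0$,
\begin{equation}\label{eq:hyp}
\#\big(P_\delta(\omega)\cap B_r\big)\leq\varepsilon_0\,\delta^{(d-1)/2}r^d\quad\text{for all }0<\delta\leq\bar\delta\text{ and }r\geq1 .
\end{equation}
Assign new positions to finitely many spheres so that the result is a strict packing. Then there is a motion which takes each of these spheres to its new position and returns all other spheres to their original positions.
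\end{thm}

We first deduce Theorem \ref{thm:main} from Theorem \ref{thm:gibbs}. We then prove Theorem \ref{thm:geom}, and last Theorem \ref{thm:gibbs}.

\section{Bounds on the slope and on the pressure}\label{sec:pressure}

\begin{lem}\label{lem:pressure}
Let $h\pi$ be a probability measure with $H(h)\leq KN$ and $I(h)<\infty$. Then
\[
\int J(f_v)\dd v\leq\sqrt{NI(h)},\qquad\int\Pi(f_v)\dd v\leq CN+\sqrt{NI(h)} .
\]
\end{lem}
\begin{proof}
Both $\sum_ie^{-v}|\nabla_{y_i}h|$ and $|\partial_vh|$ are at most $\sqrt{N\Gamma(h)}$, and $\int\sqrt{\Gamma(h)}\dd\pi\leq\sqrt{I(h)}$. This gives the first bound.

We next bound the mean volume. Let $Z(p)=\int|\Omega_V|e^{-pV}\dd V$, where $\Omega_V$ is the configuration space at volume $V$. Since $|\Omega_V|\leq V^N$, we have $Z(p/2)\leq N!\,(2/p)^{N+1}$. For $V\geq2|B_b|N$, inserting the spheres one at a time gives $|\Omega_V|\geq(V/2)^N\geq N^N$, so that $Z(p)\geq N^Ne^{-CN}$. The entropy inequality yields
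\[
\frac p2\int Vh\dd\pi\leq H(h)+\log\frac{Z(p/2)}{Z(p)}\leq CN .
\]

Let $\hat f$ be the density of $h\pi$ in the variables $(y,v)$. For fixed $y$ the allowed values of $v$ form a half-line $(v_0,\infty)$, on which $1+g_{\min}=e^{v-v_0}$. The part of it where $g_{\min}<\varepsilon$ has length at most $\varepsilon$. An integrable function on a half-line is bounded by its total variation. Hence
\[
\frac1\varepsilon\int_{\{g_{\min}<\varepsilon\}}\hat f\leq\int_{\widehat\Omega}|\partial_v\hat f|\leq d(N+1)+dp\int Vh\dd\pi+\sqrt{NI(h)} .
\]
Fatou's lemma in $v$ gives the second bound.
\end{proof}

\section{Conditions on the local states and compactness}\label{sec:gaps}

\subsection{Condition on the gaps}
The pressure controls the inverse of the second smallest gap.

\begin{lem}\label{lem:gaps}
For every non-negative $f\in W^{1,1}(\Omega)$,
\[
\mu_f\Big[\sum_{x\in\omega\cap B_1}W(x)\Big]\leq\frac C{|D|}\Big(N\int_\Omega f+J(f)+\Pi(f)\Big).
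\]
\end{lem}
\begin{proof}
Take a smooth function $\theta$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set $\varphi_1(s)=\theta(s)s^{3/2}$ for $s>0$ and $\varphi_2(z)=\theta(|z|)|z|$ for $z\in(0,\infty)^2$. The function
\[
\Phi=\sum_{i\neq j}\varphi_1(g_{ij})+\sum_{i,j,k\text{ distinct}}\varphi_2(g_{ij},g_{ik})
\]
is smooth on $\Omega$. Each index occurs in a bounded number of non-zero terms, so $|\nabla_{x_i}\Phi|\leq C$.

The Gram matrix of the gradients of $g_{ij}$ and $g_{ik}$ in $M^N$ is at least $b^{-2}$ times the identity, as one sees from the $x_j$ and $x_k$ components alone. The Hessian of $z\mapsto|z|$ in $\R^2$ is non-negative with trace $1/|z|$. By the chain rule, on the supports of the respective terms,
\[
\Delta\big[\varphi_1(g_{ij})\big]\geq c\,g_{ij}^{-1/2}-C,\qquad
\Delta\big[\varphi_2(g_{ij},g_{ik})\big]\geq c\,(g_{ij}^2+g_{ik}^2)^{-1/2}-C .
\]
Therefore $\Delta\Phi+CN\geq c\sum_iW(x_i)$.

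Let $\chi_\varepsilon=\min\{1,(2g_{\min}/\varepsilon-1)_+\}$, which vanishes near $\partial\Omega$. Almost everywhere $\nabla g_{\min}$ equals one of the $\nabla g_{ij}$, so $\sum_i|\nabla_{x_i}\chi_\varepsilon|\leq4\varepsilon^{-1}\mathbf 1_{\{g_{\min}<\varepsilon\}}$. Integration by parts gives
\[
\int\chi_\varepsilon f\,\Delta\Phi=-\int\nabla\Phi\cdot(\chi_\varepsilon\nabla f+f\nabla\chi_\varepsilon)\leq CJ(f)+\frac C\varepsilon\int_{\{g_{\min}<\varepsilon\}}f .
\]
By monotone convergence, $\int\sum_iW(x_i)f\leq C(N\int f+J(f)+\Pi(f))$. The left-hand side of the lemma is at most $|B_1|/|D|$ times this integral.
\end{proof}

\subsection{Condition on the slope}
\begin{lem}\label{lem:slope}
Let $(u,G)$ be a test pair and let $f\in W^{1,1}(\Omega)$ be non-negative. If $M=\R^d$, or if $L$ is large enough in terms of $(u,G)$, then
\[
\Big|\mu_f\Big[\sum_{x\in\omega}\nabla u(x)\,G(\sigma_x,\omega\setminus\{x\})\Big]\Big|\leq\|u\|_{L^1}\|G\|_\infty\frac{J(f)}{|D|} .
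\]
\end{lem}
\begin{proof}
Consider the term of sphere $i$, and fix the shift $z$ and the other spheres. The periodic images of sphere $i$ are too far away to affect $G$, so this factor does not depend on $x_i$. If it is non-zero, all positions $x_i\in z+\supp u$ are allowed. We may thus integrate by parts in $x_i$ with no boundary term. Integrating over the remaining variables and summing over $i$ gives the bound.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We claim that there are $\vartheta>0$ and $N_0$ such that $\dist(\mu^h,\G)\leq\varepsilon$ whenever $N\geq N_0$, $H(h)\leq KN$ and $I(h)\leq\vartheta N$. Otherwise there is a sequence of counterexamples with $N\to\infty$ and $I(h)/N\to0$, whose local states converge to a translation-invariant measure $\mu\notin\G$. Integrate Lemmas \ref{lem:gaps} and \ref{lem:slope} over $v$, and use $|D|=V\geq cN$ and Lemma \ref{lem:pressure}. Along the sequence the expectation in \ref{C1} tends to zero and the one in \ref{C2} stays bounded. The first integrand is continuous on $\X$, and the second is non-negative and lower semi-continuous. So $\mu$ satisfies \ref{C1} and \ref{C2}, which contradicts Theorem \ref{thm:gibbs}. The claim and \eqref{eq:diss} give (i) with $\tau=K/\vartheta$.

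For (ii), let $F$ be a polynomial in finitely many statistics $\sum_{x\in\omega}\phi(x,\sigma_x)$, with $\phi$ smooth and compactly supported. Such functions are dense in $C(\X)$. Let $\bar F(y,v)=\int_{\T_1}F(\omega_{Ly}-Lz)\dd z$. Then $|\nabla_{x_i}\bar F|\leq C_F/V$. Also $|\partial_v\bar F|\leq C_F$, because $\partial_v$ acts on the centres as a dilation. Hence $\Gamma(\bar F)\leq C_F/N$, and \eqref{eq:holder} gives
\[
|\mu_N(t)[F]-\mu_N(s)[F]|\leq C_F\sqrt{K|t-s|}.
\]
The curves are thus uniformly equicontinuous, and the Arzel\`a--Ascoli theorem applies. For a limit curve $\mu$, the function $t\mapsto\dist(\mu(t),\G)$ is uniformly continuous. By (i) and Fatou's lemma it exceeds any given $\varepsilon$ only on a set of finite measure. It therefore tends to zero. \qed

\section{Rearrangement of packings}\label{sec:geom}

In this section we prove Theorem \ref{thm:geom}. Constants depend only on $d$ and $b$, and we set
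\[
\alpha=\frac{d-1}2,\qquad A=48b^3,\qquad q=1+\frac1{4b},\qquad\eta=1-q^{-1/10}.
\]

\subsection{Preliminaries}
A map $T\colon\R^d\to\R^d$ is \emph{monotone} if $(Tx-Ty)\cdot(x-y)\geq0$ for all $x,y$; it need not be continuous. The interpolation $T_t=(1-t)\,\mathrm{id}+tT$, $0\leq t\leq1$, satisfies
\begin{equation}\label{eq:interp}
|T_tx-T_ty|^2=(1-t)^2|x-y|^2+2t(1-t)(Tx-Ty)\cdot(x-y)+t^2|Tx-Ty|^2 .
\end{equation}
So no distance is multiplied by less than $1-t$. A gap can be opened either by the middle term, which stretches it, or by the last term, which allows a chain of spheres to buckle. The next lemma provides many monotone maps to choose from.

\begin{lem}\label{lem:cells}
Let $Q\subset\R^d$ be finite and non-empty, let $w>0$, and put $\rho=(w\,\#Q/|B_1|)^{1/d}$. There are sets $S_x$, $x\in Q$, of volume $w$ with the following property. Every choice of points $Tx\in S_x$ extends to a monotone map $T$ on $\R^d$ such that $|Tx-x|\leq\rho$ for all $x$, and $Tx=x$ if $x$ is at distance at least $\rho$ from $Q$.
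\end{lem}
\begin{proof}
For $a\in\R^Q$ let $\phi_a(y)=\max_{x\in Q}(a_x-|y-x|^2)_+$. Since $\int\phi_a\geq c(\max_xa_x)_+^{1+d/2}$, the continuous function $w\sum_xa_x-\int\phi_a$ tends to $-\infty$ as $|a|\to\infty$. Let $a$ be a maximiser, write $\phi=\phi_a$, and set
\[
S_x=\{y:a_x-|y-x|^2=\phi(y)\}.
\]
Ties in the definition of $\phi$ occur only on finitely many hyperplanes and spheres. We may therefore differentiate under the integral with respect to $a_x$, which gives $|S_x|=w$ and in particular $a_x>0$. The set $\{\phi>0\}$ has volume at most $w\,\#Q$ and contains the ball of radius $\sqrt{a_x}$ about each $x\in Q$. Hence $a_x\leq\rho^2$.

For each $x\in\R^d$, let $Tx$ be any minimiser of $y\mapsto|y-x|^2+\phi(y)$. For $x\in Q$ the minimisers are exactly the points of $S_x$. Adding the minimality inequalities for two points shows that $T$ is monotone. Comparison with $y=x$ gives $|Tx-x|^2\leq\phi(x)$, from which the last two assertions follow.
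\end{proof}

\begin{lem}\label{lem:select}
Let $Q$ be a finite non-empty subset of a packing, let $\delta>0$, and take $w=\kappa(2A)^d\delta^{-\alpha}$ in Lemma \ref{lem:cells}. Then $T$ can be chosen so that all distinct $x,y\in Q$ with $g(x,y)<1$ satisfy
\begin{equation}\label{eq:alt}
(Tx-Ty)\cdot(x-y)\geq A\qquad\text{or}\qquad|Tx-Ty|\geq A\delta^{-1/2}.
\end{equation}
\end{lem}
\begin{proof}
Choose the points $Tx$ one at a time. Suppose that $Ty$ has been chosen and $g(x,y)<1$. By monotonicity, every $z\in S_x$ satisfies $(z-Ty)\cdot(x-y)\geq0$. Since $|x-y|\geq1$, the choices $Tx=z$ which violate \eqref{eq:alt} lie in a cylinder of height $A$ and radius $A\delta^{-1/2}$. Its volume is at most $A(2A)^{d-1}\delta^{-\alpha}$. There are at most $\kappa$ such cylinders, and they cover at most half of $S_x$.
\end{proof}

The exponent in \eqref{eq:hyp} comes from the volume of these cylinders.

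\subsection{Opening the gaps}
\begin{defn}[Deformation]
A \emph{deformation} is a family of maps $F_s\colon\R^d\to\R^d$, $s\in[0,1]$, such that $F_0=\mathrm{id}$ and $s\mapsto F_sx$ is continuous for each $x$. It is \emph{admissible} for a packing if applying it to the centres defines a motion. Its \emph{displacement} is $\sup_{s,x}|F_sx-x|$. It has \emph{loss} at most $\lambda$ if
\[
1+|F_sx-F_sy|\geq(1-\lambda)(1+|x-y|)\quad\text{for all }s,x,y .
\]
\end{defn}

Displacement and loss are subadditive under concatenation. If two non-overlapping spheres with gap $g$ are carried by a deformation of loss at most $\lambda$, their gap $g'$ satisfies at all times
\begin{equation}\label{eq:loss}
1+g'\geq(1-2\lambda)(1+g).
\end{equation}

\begin{lem}[One scale]\label{lem:step}
There are $\varepsilon_1>0$ and $R_*\geq1$ with the following property. Let $0<\delta\leq\frac18$ and $R\geq R_*$. Let $\zeta$ be a strict packing such that
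\[
g_1\geq\delta\text{ on }\zeta\cap B_R,\qquad\#\big(P_{2\delta}(\zeta)\cap B_R\big)\leq\varepsilon_1\delta^\alpha R^d .
\]
Then $\zeta$ has an admissible deformation, with loss at most $\delta$ and displacement at most $\delta R$, after which $g_1\geq q\delta$ for every sphere centred in $B_{(1-\eta)R}$.
\end{lem}
\begin{proof}
Take $R_*=16b/\eta$. Call \emph{bond} a pair of spheres with gap below $2\delta$ and at least one centre in $B_{(1-\eta/2)R}$. Bonds have length at most $2b\leq\eta R/8$. A bond is \emph{crowded} if one of its endpoints belongs to $P_{2\delta}(\zeta)$, and \emph{isolated} otherwise. All other gaps at the endpoints of an isolated bond are at least $2\delta$, so an isolated bond shares no endpoint with another bond.

\emph{Step 1: crowded bonds.} Let $Q$ be the set of their endpoints, so that $\#Q\leq(\kappa+1)\varepsilon_1\delta^\alpha R^d$. Take $T$ from Lemma \ref{lem:select}, or $T=\mathrm{id}$ if $Q$ is empty. The powers of $\delta$ cancel in $w\,\#Q$, and we fix $\varepsilon_1$ so small that $\rho\leq\eta R/8$. Then $T$ is the identity outside $B_R$.

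Apply $T_s$ for $0\leq s\leq t:=\delta/(8b)$. By \eqref{eq:interp}, gaps that were at least $\delta$ stay at least $\delta-2t>0$, and gaps that were at least $2\delta$ stay at least $2\delta-2t$. Every pair containing a moving sphere had gap at least $\delta$, so this is a motion. By \eqref{eq:interp} and \eqref{eq:alt}, the final gap $g'$ of a crowded bond satisfies
\[
(1+g')^2\geq(1-t)^2+b^{-2}\min\{tA,\;t^2A^2/\delta\}\geq1-\frac\delta4+6\delta\geq(1+2\delta)^2 .
\]

\emph{Step 2: isolated bonds.} Move the two endpoints of every isolated bond away from each other along the line joining them, each by $\delta/4$. The gap of the bond increases to at least
\[
\delta-2t+\frac\delta{2b}=q\delta .
\]
Crowded bonds are not affected. Gaps that were at least $2\delta$ before Step 1 stay at least
\[
2\delta-2t-\frac\delta2\geq\frac54\delta\geq q\delta .
\]
This is again a motion, and every sphere which started in $B_{(1-\eta/2)R}$ ends with $g_1\geq q\delta$.

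We regard Step 2 as a deformation by leaving all other points of $\R^d$ at rest. Throughout the two steps, a distance $r$ stays at least $(1-t)r-\delta/2$, so the loss is at most $\delta$. The displacement is at most $t\eta R/8+\delta/4\leq\delta\eta R/2$. In particular, every sphere which ends in $B_{(1-\eta)R}$ started in $B_{(1-\eta/2)R}$.
\end{proof}

Each application of Lemma \ref{lem:step} sacrifices a fixed fraction of the radius. We can afford this because only logarithmically many scales are present in a large ball.

\begin{lem}[All scales]\label{lem:open}
Let $\varepsilon_0=\varepsilon_1(24b)^{-\alpha}2^{-d}$, and let $\xi$ be a strict packing satisfying \eqref{eq:hyp}. For every sufficiently small $\delta>0$ there are arbitrarily large $R$ for which $\xi$ has an admissible deformation, with loss at most $5b\delta$ and displacement at most $R/4$, after which $g_1\geq\delta$ for every sphere centred in $B_R$.
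\end{lem}
\begin{proof}
For a large integer $n$ and $0\leq k\leq n$, put
\[
\delta_k=\delta q^{k-n},\qquad R_k=q^{(2n-k)/10}.
\]
Then $R_{k+1}=(1-\eta)R_k$ and $\delta_0=\delta R_0^{-5}$. The final radius $R:=R_n=q^{n/10}$ is as large as we please.

By \eqref{eq:hyp}, the set $P_{4b\delta_0}(\xi)\cap B_{2R_0}$ has at most $CR_0^{d-5\alpha}$ points. Since $5\alpha>d$, it is empty for large $n$. Consider the pairs with gap below $4b\delta_0$ and a centre in $B_{R_0+1}$. They are disjoint, and all other gaps at their endpoints are at least $4b\delta_0$. Move the endpoints of each such pair apart, each by $b\delta_0/2$. This deformation is admissible, its loss and displacement are at most $b\delta_0$, and afterwards $g_1\geq\delta_0$ in $B_{R_0}$.

We now apply Lemma \ref{lem:step} with $(\delta_k,R_k)$ for $k=0,\dots,n-1$. Suppose that the steps before $k$ have been made, where $0\leq k\leq n$, and call the current packing $\zeta_k$. Then $g_1\geq\delta_k$ on $\zeta_k\cap B_{R_k}$. The total loss so far is at most
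\[
b\delta_0+\sum_{j<k}\delta_j\leq5b\delta_k .
\]
Since $\delta_jR_j$ grows geometrically with ratio $q^{9/10}$, the total displacement is at most
\[
b\delta_0+\sum_{j<k}\delta_jR_j\leq C\delta_kR_k\leq R_k/4
\]
for small $\delta$. If $20b\delta\leq1$, then by \eqref{eq:loss} a pair with gap below $2\delta_k$ in $\zeta_k$ had gap below $24b\delta_k$ in $\xi$. If also $24b\delta\leq\bar\delta$, it follows that
\[
\#\big(P_{2\delta_k}(\zeta_k)\cap B_{R_k}\big)\leq\#\big(P_{24b\delta_k}(\xi)\cap B_{2R_k}\big)\leq\varepsilon_1\delta_k^\alpha R_k^d .
\]
So the induction continues. The bounds for $k=n$ are those claimed.
\end{proof}

\subsection{Proof of Theorem \ref{thm:geom}}
Once the gaps are bounded below in a large ball, spheres can be carried around inside cavities.

\begin{lem}\label{lem:bubble}
Let $m\geq1$, $0<\delta\leq1$ and $R\geq16bm/\delta$. Let $\zeta$ be a strict packing with $g_1\geq\delta$ on $\zeta\cap B_R$. Let $z,z'\in(B_{R/2})^m$ be two placements of $m$ additional labelled spheres, in each of which all gaps involving these spheres are at least $\delta$. Then a motion leads from $\zeta\cup z$ to $\zeta\cup z'$ and returns each sphere of $\zeta$ to its place.
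\end{lem}
\begin{proof}
Put $\beta=\delta/(4m)$. For $0\leq a\leq2b$ define
\[
u_a(y)=(a-\beta|y|)_+\frac y{|y|},\quad u_a(0)=0,\qquad\Psi_{a,z}(y)=y+\sum_{k=1}^mu_a(y-z_k).
\]
The map $\Psi_{a,z}$ is the identity outside $B_R$. The map $u_a(y)+\beta y=\max\{a,\beta|y|\}\,y/|y|$ is a subgradient of a convex function, hence monotone. So $\Psi_{a,z}$ multiplies no distance by less than $1-\delta/4$, and gaps of size at least $\delta$ stay positive. Moreover, for $y\neq z_k$,
\[
\big(\Psi_{a,z}(y)-\Psi_{a,z}(z_k)\big)\cdot(y-z_k)\geq(1-m\beta)|y-z_k|^2+a|y-z_k| ,
\]
so that
\begin{equation}\label{eq:cavity}
|\Psi_{a,z}(y)-\Psi_{a,z}(z_k)|\geq a .
\end{equation}

First apply $\Psi_{a,z}$ to $\zeta\cup z$, with $a$ increasing from $0$ to $2b$. Next join $z$ to $z'$ by a path $z(s)$ in $(B_{R/2})^m$ along which the $m$ points are distinct and avoid the centres of $\zeta$. Such a path exists because the excluded set is a finite union of affine subspaces of codimension $d\geq2$. The centres of $\Psi_{2b,z(s)}(\zeta\cup z(s))$ depend continuously on $s$. By \eqref{eq:cavity}, the additional spheres stay at distance at least $2b$ from all others, so these are strict packings. Finally let $a$ decrease to $0$, with $z'$ fixed.
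\end{proof}

To prove the theorem, let $z$ and $z'$ be the old and new positions of the $m$ chosen spheres, and let $\xi$ consist of the other spheres. Then $\xi$ satisfies \eqref{eq:hyp}. In both $\xi\cup z$ and $\xi\cup z'$, the gaps involving a chosen sphere are at least some $\gamma>0$. Choose $\delta$ small enough for Lemma \ref{lem:open} and such that
\[
(1-10b\delta)(1+\gamma)\geq1+\delta .
\]
Take the deformation $(F_s)$ of that lemma with $R\geq16bm/\delta$ so large that $z,z'\in(B_{R/4})^m$.

By \eqref{eq:loss}, the same deformation is admissible for both $\xi\cup z$ and $\xi\cup z'$, and the gaps involving the chosen spheres stay at least $\delta$. The points of $F_1z$ and $F_1z'$ lie in $B_{R/2}$. Lemma \ref{lem:bubble} therefore joins $F_1\xi\cup F_1z$ to $F_1\xi\cup F_1z'$. Running the motion $F_s(\xi\cup z')$ backwards completes the proof. \qed

\section{Identification of the limit}\label{sec:gibbs}

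Let $\mu$ be as in Theorem \ref{thm:gibbs}. By \ref{C2} and translation invariance, almost every packing is strict.

\begin{lem}\label{lem:typical}
For $\mu$-almost every $\omega$,
\[
\sup_{r\geq1}r^{-d}\,\#\big(P_\delta(\omega)\cap B_r\big)=o(\delta)\quad\text{as }\delta\to0 .
\]
In particular, \eqref{eq:hyp} holds almost surely when $d\leq3$.
\end{lem}
\begin{proof}
Let $\phi_k(\omega)=\#(P_{2^{-k}}(\omega)\cap B_1)$. Then $\sum_{k\geq0}2^k\phi_k\leq2\sum_{x\in\omega\cap B_1}g_2(x)^{-1}$, so $\sum_k2^k\mu[\phi_k]<\infty$. Wiener's maximal ergodic inequality \cite{Wiener} states that, for translation-invariant $\mu$, non-negative $\phi$ and $a>0$,
\[
\mu\Big(\sup_{r>0}\frac1{|B_r|}\int_{B_r}\phi(\omega-z)\dd z>a\Big)\leq\frac{C\mu[\phi]}a .
\]
We have $\#(P_{2^{-k}}(\omega)\cap B_r)\leq|B_1|^{-1}\int_{B_{r+1}}\phi_k(\omega-z)\dd z$. So, for $\delta=2^{-k}$, the supremum in the statement exceeds $\varepsilon2^{-k}$ with probability at most $C\varepsilon^{-1}2^k\mu[\phi_k]$. The Borel--Cantelli lemma and monotonicity in $\delta$ give the result.
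\end{proof}

\begin{lem}\label{lem:const}
For every open ball $B$, the law of $X_B$ given $e_B$ almost surely has a density which is constant on each connected component of $\A(e_B)$.
\end{lem}
\begin{proof}
Disintegrate the reduced Campbell measure of $\mu$ on $B$, writing
\[
\mu\Big[\sum_{x\in\omega\cap B}F(x,\sigma_x,\omega\setminus\{x\})\Big]=\iint F(x,\sigma,\xi)\,\nu_{\sigma,\xi}(\mathrm dx)\,\Lambda(\mathrm d\sigma,\mathrm d\xi).
\]
Let $B'\subset B$ be a ball and $u\in C_c^\infty(B')$. The functions $G$ allowed in a test pair determine finite signed measures on $O_{B'}$. So \ref{C1} gives $\int\nabla u\dd\nu_{\sigma,\xi}=0$ for $\Lambda$-almost every $(\sigma,\xi)\in O_{B'}$. Take countably many balls and test functions, and use a partition of unity. It follows that almost every $\nu_{\sigma,\xi}$ has zero distributional gradient on the open set $E_{\sigma,\xi}\subset B$ of positions with positive gaps to $\xi$. Consequently
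\begin{equation}\label{eq:ibp}
\mu\Big[\sum_{x\in\omega\cap B}\nabla_xF(x,\sigma_x,\omega\setminus\{x\})\Big]=0
\end{equation}
for every Borel function $F$ such that $\nabla_xF$ is bounded and $F(\cdot,\sigma,\xi)\in C_c^1(E_{\sigma,\xi})$.

Fix $n\geq1$ and $\psi\in C_c^\infty(B^n)$. Let $Y$ be a bounded Borel function of the environment $e$ which vanishes unless $e$ has $n$ inner spheres and $\supp\psi\subset\A(e)$. If $\xi$ has $n-1$ centres in $B$, define $F(x,\sigma,\xi)$ as the sum of $Y(e)\psi(x,x_2,\dots,x_n)$ over all orderings $x_2,\dots,x_n$ of these centres, with $e$ the corresponding environment. Otherwise set $F=0$. Then \eqref{eq:ibp} says that $Y(e_B)\nabla_{x_1}\psi(X_B)$ has mean zero. The same argument applies to the other indices.

Using countably many $\psi$, we conclude that the conditional law of $X_B$ almost surely has zero gradient on $\A(e_B)$. It is carried by this set because the packing is strict.
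\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gibbs}]
Fix an open ball $B$, and let $\varrho$ be the locally constant conditional density given by Lemma \ref{lem:const}. Apply the same lemma to $B_k$, for each integer $k$ with $B\subset B_k$. The law of $X_B$ given $e_B$ is obtained from that of $X_{B_k}$ given $e_{B_k}$ by conditioning further on which spheres are centred in $B$ and on the positions of the others. So $\varrho$ is proportional to a slice of the locally constant density for $B_k$. Hence, for almost every $e_B$ and all such $k$, the density $\varrho$ takes the same value at any two points of $\A(e_B)$ joined by a motion whose moving centres stay in $B_k$.

By Lemma \ref{lem:typical}, for almost every $e_B$ some point of $\A(e_B)$ gives a strict packing satisfying \eqref{eq:hyp}. By Theorem \ref{thm:geom}, this point is joined to every other point of $\A(e_B)$ by a motion, and each motion takes place in some $B_k$. Thus $\varrho$ is constant on $\A(e_B)$.
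\end{proof}

\section{Extensions}\label{sec:ext}

In the two settings below, the dynamics is defined as in Definition \ref{def:dyn}, with $\Gamma(F)=|\nabla F|^2$ on $\Omega$ and the indicated measure $\pi$. We assume $d\in\{2,3\}$ and $H(h_0)\leq KN$. Let $\bar h$ be the average of $h_t$ over $[0,\tau_N]$, and let $\bar f_N$ be the Lebesgue density of $\bar h\pi$. By \eqref{eq:diss} and convexity,
\begin{equation}\label{eq:avg}
H(\bar h)\leq KN,\qquad I(\bar h)\leq KN/\tau_N .
\end{equation}

\subsection{Extension to fixed volume}
At fixed volume, arrest is possible only if the pressure diverges.

\begin{thm}
Let $\pi$ be uniform on $\Omega\subset\T_{L_N}^N$, and let $\tau_N\to\infty$ arbitrarily slowly. If $\Pi(\bar f_N)=O(N)$, then every limit point of $\mu_{\bar f_N}$ belongs to $\G$.
\end{thm}
\begin{proof}
By \eqref{eq:avg}, $J(\bar f_N)\leq\sqrt{NI(\bar h)}=o(N)$. Since $L_N^d\geq cN$, Lemmas \ref{lem:gaps} and \ref{lem:slope} give \ref{C1} and \ref{C2} in the limit, and Theorem \ref{thm:gibbs} applies.
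\end{proof}

\subsection{Extension to the hydrodynamic scale}
For a confined cloud observed over diffusive times, the pressure bound is automatic. We obtain the local Gibbs property at all densities.

\begin{thm}\label{thm:hydro}
Let $U\in C^1(\R^d)$ satisfy $U(x)\geq c|x|^2-C$ and $|\nabla U(x)|\leq C(1+|x|)$. Put $L=N^{1/d}$ and $U_N(x)=\sum_iU(x_i/L)$, and let $\dd\pi\propto e^{-U_N}\dd x$ on $\Omega\subset(\R^d)^N$. Fix $\tau>0$ and a ball $D_0$, and take $\tau_N=\tau L^2$ and $D=LD_0$. Then every limit point of $\mu_{\bar f_N}$ belongs to $\G$.
\end{thm}
\begin{proof}
Inserting the spheres one at a time in a ball of radius $CL$ shows that $\int_\Omega e^{-U_N}\geq(cL^d)^N$. For small $a>0$ we also have $\int e^{a|x|^2/L^2-U_N}\leq(CL^d)^N$. The entropy inequality then gives $\int|x|^2\bar f_N\leq CNL^2$. Together with \eqref{eq:avg}, this yields
\[
\int\frac{|\nabla\bar f_N|^2}{\bar f_N}\leq2I(\bar h)+2\int|\nabla U_N|^2\bar f_N\leq\frac{CN}{L^2}.
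\]
Hence $J(\bar f_N)\leq CN/L$. Now write $x=e^vy$, with $y$ on the unit sphere of $\R^{dN}$. The half-line argument of Lemma \ref{lem:pressure}, applied to $e^{dNv}\bar f_N(e^vy)$, gives
\[
\Pi(\bar f_N)\leq dN+\int|x|\,|\nabla\bar f_N|\leq CN .
\]
We have $|D|=|D_0|N$, and the limit points are translation invariant because the radius of $D$ diverges. Lemmas \ref{lem:gaps} and \ref{lem:slope} and Theorem \ref{thm:gibbs} conclude the proof.
\end{proof}

\subsection{Remaining questions}
The time $\tau$ in Theorem \ref{thm:main} is obtained by compactness, and we have no estimate of its growth with $p$. The theorem does not say which Gibbs measures are approached, nor whether Gibbs measures can themselves be amorphous solids. Theorem \ref{thm:hydro} does not give the hydrodynamic equation, for which one would also have to exclude a concentration of the contact forces on a vanishing fraction of the spheres. Finally, the restriction $d\leq3$ is used only in the last sentence of Lemma \ref{lem:typical}. We do not know whether arrest at finite pressure can occur for $d\geq4$.

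\end{document}
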